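# A variable metric method with extrapolation for $\ell_\infty$ and $\ell_1$ regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fast methods for $\ell_\infty$ regression reduce it to a sequence of weighted least squares problems. For $d$ unknowns and relative error $\varepsilon$, the best known bound on the length of this sequence is $\widetilde O(\min\{d^{1/3}\varepsilon^{-2/3},d^{1/2}\})$. We show that $\widetilde O((d/\varepsilon)^{1/3})$ least squares problems suffice, so the exponent $2/3$ can be halved without raising the exponent of $d$. The method takes extrapolated proximal steps in a metric that is inversely proportional to the current slacks, and it also solves the dual $\ell_1$ problem. For $\ell_1$ regression with known bounds on the optimal residuals, the same scaling improves the dimension-free rate $O(1/\varepsilon)$ of smoothing methods to $\widetilde O(1/\sqrt\varepsilon)$.

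## 1 Introduction

The subject of this paper is the pair of dual linear programs
$$\gamma^*=\max\{c^Tx:\ \|Ax\|_\infty\le1\}=\min\{\|\xi\|_1:\ A^T\xi=c\},\tag{1}$$
where $A\in\mathbb R^{m\times d}$ has full column rank and no zero row, and $c\neq0$. The first program contains Chebyshev regression, $\min_x\|Ax-b\|_\infty$. The second is basis pursuit and contains least absolute deviation regression.

We call a *solve* the solution of one system $A^T\Omega Ax=v$ with $\Omega$ positive and diagonal. As is customary, we count the solves needed to reach relative error $\varepsilon\in(0,1)$ in exact arithmetic. Each solve may be accompanied by $O(1)$ products with $A$ or $A^T$ and $O(m)$ scalar operations. The symbol $\widetilde O$ hides powers of $\ell=\ln(4m/\varepsilon)$.

The known bounds come from two lines of work.

**Width reduction and extrapolation.** Christiano et al. [6] obtained $\widetilde O(m^{1/3})\,\mathrm{poly}(1/\varepsilon)$ solves for flow problems, and Chin et al. [5] extended this to regression. Ene and Vladu [9] reached $\widetilde O(m^{1/3}\varepsilon^{-2/3}+\varepsilon^{-2})$, and Carmon et al. [3] reached $\widetilde O(m^{1/3}\varepsilon^{-2/3})$. Jambulapati, Liu and Sidford [10] then replaced $m$ by $d$. Their bound was recently extended to group norms with the same exponents [17].

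In [3, 10] all constraints are smoothed at scale $\varepsilon$. In a suitable fixed metric the Hessian is then nearly constant on balls of radius about $\varepsilon$, and the solution lies at distance about $\sqrt m$ or $\sqrt d$. The number of extrapolated steps is the ratio of these lengths to the power $2/3$. This power is optimal for methods that only minimize over such balls [3].

**Variable metrics.** Interior point methods adapt the metric to the slacks at every step. They need $\widetilde O(\sqrt m)$ solves [21], or $\widetilde O(\sqrt d)$ with the weights of Lee and Sidford [16]. In first-order optimization, Bonettini, Porta and Ruggiero [2] showed that extrapolation keeps its rate in a variable metric, provided the growth of the metric is summable. Their metrics come from the split gradient rule [14], which scales each coordinate by a weight divided by its distance from the boundary.

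**Main contribution.** To our knowledge it has been open whether the exponent $2/3$ can be lowered while keeping the factor $d^{1/3}$. We settle this by combining extrapolation with a split gradient metric, as in [2].

- Both programs in (1), and hence $\ell_\infty$ regression, can be solved with $\widetilde O((d/\varepsilon)^{1/3})$ solves (Theorem 3.1). This improves on both [10] and [16] throughout the range $d^{-1/2}\ll\varepsilon\ll1$. At $\varepsilon=d^{-1/4}$ the count drops from $d^{1/2}$ to $d^{5/12}$.
- Overdetermined $\ell_1$ regression can be solved deterministically with $\widetilde O((m/\varepsilon)^{1/3})$ solves (Corollary 4.2).
- If bounds on the optimal $\ell_1$ residuals are known and sum to $B$, then additive error $\varepsilon B$ takes $O(\varepsilon^{-1/2}\ln(2/\varepsilon))$ solves in any dimension (Theorem 4.1).

Our metrics have the form $\sum_i(w_i/z_i)a_ia_i^T$, where the $z_i$ are slacks and the weights $w_i$ sum to $O(d)$. Their growth need not be summable, so we replace that hypothesis of [2] by a geometric estimate. If the slacks come from a weighted analytic center, the set of nearly optimal points has diameter $O(\sqrt d)$ in this metric. If each constraint is smoothed at the scale of its own slack, the Hessian is nearly constant on balls of radius about $\sqrt\varepsilon$. The ratio thus falls from $\sqrt d/\varepsilon$ to $\sqrt{d/\varepsilon}$.

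Several ingredients are known. The rate in Section 3.1 is that of [3]. We reprove it with the scheme of Monteiro and Svaiter [18] and a fixed schedule in the manner of [13]. The telescoping product in Lemma 3.5 comes from Cohen, Cousins, Lee and Yang [7], who use it with a fixed center. Ellipsoid constraints linear in the slacks appear in [12], and the existence of good roundings of nearly symmetric bodies is studied in [1]. What is new is that the center and the weights are updated together, and that the metric of one stage makes the next one cheap to compute.

Section 2 contains preliminary lemmas. The method is stated and analyzed in Section 3 and applied to regression in Section 4. Section 5 concludes.

## 2 Notation, definitions and basic results

Let $n=2m$, and let $a_1^T,\dots,a_n^T$ be the rows of $A$ followed by those of $-A$. Put
$$z_i(x)=1-a_i^Tx,\qquad K=\{x:z(x)\ge0\},\qquad S(\Gamma)=\{x\in K:c^Tx\ge\gamma^*-\Gamma\}.$$
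On $K$ we have $0\le z_i\le2$. A *metric* is a matrix $D=\sum_i\omega_ia_ia_i^T$ with known weights $\omega_i>0$, so a linear system in $D$ is one solve. We write $\|h\|_D^2=h^TDh$. All constants in $O(\cdot)$ are absolute.

The first lemma is the usual estimate of leverage scores [22].

**Lemma 2.1.** *Let $D$ be a metric and $\sigma_i=\omega_ia_i^TD^{-1}a_i$. Then $0<\sigma_i\le1$ and $\sum_i\sigma_i=d$. With $k$ solves one can compute $w$ such that, with probability at least $1-2ne^{-k/32}$, we have $\sigma_i\le w_i\le3\sigma_i$ for all $i$.*

*Proof.* The $\sigma_i$ are the diagonal entries of the orthogonal projector $\Pi$ of rank $d$ with entries $\sqrt{\omega_i\omega_j}\,a_i^TD^{-1}a_j$. If $g$ is a standard Gaussian vector, then $\Pi g$ costs one solve and $(\Pi g)_i$ has variance $\sigma_i$. Let $w_i$ be twice the mean of $k$ independent copies of $(\Pi g)_i^2$, and use $\Pr(|\chi_k^2/k-1|\ge1/2)\le2e^{-k/32}$. $\square$

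**Definition 2.1.** A convex $C^2$ function $F$ is *$(D,L)$-stable* if, for all $x$ and $h$,
$$\nabla^2F(x)\preceq LD,\qquad \nabla^2F(x+h)\preceq e^{\|h\|_D}\,\nabla^2F(x).$$

The stable functions used below have Hessians that are metrics. Fix such an $F$ and a point $y$. For $\lambda>0$ let $x_\lambda$ minimize $G_\lambda(x)=F(x)+\frac\lambda2\|x-y\|_D^2$, and set
$$\nu(x,\lambda)=\lambda^{-1/2}\|\nabla G_\lambda(x)\|_{Q^{-1}},\qquad Q=\nabla^2G_\lambda(x).$$

**Lemma 2.2.** *(i) If $\nu=\nu(x,\lambda)\le1/4$, then $\|x-x_\lambda\|_D\le1$, and the Newton iterate $x^+$ for $G_\lambda$ satisfies $\nu(x^+,\lambda)\le\nu^2$.*

*(ii) For $0\le\tau<1$ we have $\nu(x,(1-\tau)\lambda)\le(\nu(x,\lambda)+\tau\|x-y\|_D)/(1-\tau)$.*

*Proof.* (i) The step $h=x^+-x$ has $\|h\|_Q=\sqrt\lambda\,\nu$, hence $\|h\|_D\le\nu$. Moreover
$$\nabla G_\lambda(x^+)=\int_0^1\big(\nabla^2F(x+th)-\nabla^2F(x)\big)h\,dt .$$
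The matrix in the integrand lies between $\pm(e^{t\nu}-1)Q$, and $\nabla^2G_\lambda(x^+)\succeq e^{-\nu}Q$. Therefore $\nu(x^+,\lambda)\le e^{3\nu/2}\nu^2/2\le\nu^2$. Repeated Newton steps converge to $x_\lambda$, and their lengths sum to less than $1$.

(ii) The gradient changes by $-\tau\lambda D(x-y)$, whose $Q^{-1}$-norm is at most $\tau\sqrt\lambda\|x-y\|_D$. The new Hessian is at least $(1-\tau)Q$. $\square$

It follows that the cost of a proximal step is governed by its length.

**Lemma 2.3.** *Let $\Delta=\|x_\lambda-y\|_D$. A point $x$ with $\|\nabla G_\lambda(x)\|_{D^{-1}}\le\lambda$ can be computed with*
$$O\big((1+\Delta)\ln[(2+\Delta)(2+L/\lambda)]\big)$$
*solves. Any such point satisfies $\Delta\le1+\|x-y\|_D$.*

*Proof.* Start from $x=y$ and $\lambda'=\max\{\lambda,4\|\nabla F(y)\|_{D^{-1}}\}$, so that $\nu(x,\lambda')\le1/4$. While $\lambda'>\lambda$, take a Newton step for $G_{\lambda'}$ and then replace $\lambda'$ by
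$$\max\{\lambda,(1-\tau)\lambda'\},\qquad \tau=\frac1{16(1+\|x-y\|_D)} .$$
By Lemma 2.2 the bound $\nu(x,\lambda')\le1/4$ is preserved.

Adding the inequalities $G_\lambda(x_\lambda)\le G_\lambda(x_{\lambda'})$ and $G_{\lambda'}(x_{\lambda'})\le G_{\lambda'}(x_\lambda)$ shows that $\|x_{\lambda'}-y\|_D\le\Delta$. Hence $\tau\ge1/(16(2+\Delta))$. Since $\|\nabla F(y)\|_{D^{-1}}\le(\lambda+L)\Delta$, the loop has the stated length.

Once $\lambda'=\lambda$, we have $\|\nabla G_\lambda(x)\|_{D^{-1}}\le\sqrt{\lambda(\lambda+L)}\,\nu(x,\lambda)$, so $O(\ln(2+L/\lambda))$ further Newton steps suffice. Finally, strong convexity gives $\|x-x_\lambda\|_D\le1$, which proves the last claim. $\square$

## 3 A variable metric method with extrapolation

The method has two levels. The inner level minimizes a stable function.

> **Algorithm 1 (proximal steps with extrapolation).**
> Given a $(D,L)$-stable $F$, a point $x^{(0)}$, a radius $\varrho\ge3$ and an integer $N$, set $\theta=\varrho^{-2/3}$, $v^{(0)}=x^{(0)}$ and $\lambda_k=L\theta^{-2}(1-\theta)^{k+1}$.
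>
> For $k=0,\dots,N-1$:
>
> 1. Set $y^{(k)}=(1-\theta)x^{(k)}+\theta v^{(k)}$.
> 2. Compute $x^{(k+1)}$ by Lemma 2.3 with $y=y^{(k)}$ and $\lambda=\lambda_k$.
> 3. Set $v^{(k+1)}=v^{(k)}-(\theta\lambda_k)^{-1}D^{-1}\nabla F(x^{(k+1)})$.

With exact proximal steps, Step 1 is the extrapolation $y^{(k)}=x^{(k)}+(1-\theta)(x^{(k)}-x^{(k-1)})$. The metrics $\lambda_kD$ decrease, which costs nothing in an energy argument of the type used in [2].

The outer level changes $D$. Its parameters are
$$\mu=\frac\varepsilon{16},\quad R=\sqrt{\frac{648\,d}\mu},\quad p=\Big\lceil\log_2\frac{24n}\varepsilon\Big\rceil,\quad\kappa=4(p+2),\quad J=\lceil\log_2 3n\rceil,$$
together with a sufficiently large absolute constant $C_0$. Given an interior point $x$ of $K$, a number $\Gamma>0$ and weights $w>0$, define
$$F(y)=-\frac{24}\Gamma\,c^Ty+\sum_{i=1}^n\psi_i\Big(\frac{z_i(y)}{z_i(x)}\Big),\qquad
\psi_i(u)=-\frac{w_i}{\|w\|_1}\ln u+\frac{(2u)^{-p}}{np}\quad(u\ge\tfrac14).\tag{2}$$
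For $u<1/4$, the function $\psi_i$ is continued by its second order Taylor polynomial at $1/4$. It is convex, decreasing and $C^2$. The function $F$ has a minimizer, because along every direction some slack tends to $-\infty$ and its term grows quadratically.

> **Algorithm 2 (change of metric).**
> Each stage sets $w^{(1)}=(1/n,\dots,1/n)$ and performs the following steps for $j=1,\dots,J$.
>
> 1. In the initial stage set $y_j=0$. In later stages let $y_j$ be the output of Algorithm 1 for the function (2) with $w=w^{(j)}$. Use the metric $\kappa^2D$, the starting point $x$, and $L=2^p$, $\varrho=\kappa R$, $N=\lceil C_0\ell\varrho^{2/3}\rceil$.
> 2. Set $D_j=\sum_i\dfrac{w_i^{(j)}}{z_i(y_j)}\,a_ia_i^T$.
> 3. Compute $w^{(j+1)}$ from $D_j$ by Lemma 2.1, using $\lceil C_0\ell\rceil$ fresh samples.
>
> The stage ends with
> $$x\leftarrow\frac{1-\mu}J\sum_jy_j,\qquad D\leftarrow\frac1{\mu J}\sum_jD_j .$$
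> Set $\Gamma=R\|c\|_{D^{-1}}$ after the initial stage and $\Gamma\leftarrow3\Gamma/4$ after each later one. Stop when $\Gamma\le\varepsilon\,c^Tx$.

We shall prove that the following properties hold after every stage.

- **(A1)** $x\in S(\Gamma)$, and $z_i(x)\ge\mu$ for all $i$.
- **(A2)** $|a_i^Th|\le z_i(x)\|h\|_D$ for all $i$ and $h$, and the weights of $D$ sum to at most $12d/\mu^2$.
- **(A3)** $\|y'-y''\|_D\le R$ for all $y',y''\in S(\Gamma)$.

If (A1) holds and the algorithm has not stopped, then $\Gamma>\varepsilon(\gamma^*-\Gamma)$. Hence
$$\gamma^*\le2\Gamma/\varepsilon.\tag{3}$$

### 3.1 Convergence rate of the inner method

Here $\|\cdot\|$ stands for $\|\cdot\|_D$, and $\hat x$ is a minimizer of $F$ with $\|x^{(0)}-\hat x\|\le\varrho$. Define
$$E_k=\frac{2\,(F(x^{(k)})-F(\hat x))}{\theta^2\lambda_{k-1}}+\|v^{(k)}-\hat x\|^2 .$$

**Lemma 3.1.** *The iterates of Algorithm 1 satisfy*
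$$E_{k+1}+\theta^{-2}\|x^{(k+1)}-y^{(k)}\|^2\le E_k+\theta^{-2}.$$

*Proof.* By a linear change of variables assume $D=I$. Let $g=\nabla F(x^{(k+1)})$. Convexity gives
$$F(x^{(k+1)})-(1-\theta)F(x^{(k)})-\theta F(\hat x)\le g^T(x^{(k+1)}-y^{(k)})+\theta\,g^T(v^{(k)}-\hat x).$$
Multiply by $2/(\theta^2\lambda_k)$ and use $\lambda_k=(1-\theta)\lambda_{k-1}$. By Step 3,
$$\frac{2g^T(v^{(k)}-\hat x)}{\theta\lambda_k}=\|v^{(k)}-\hat x\|^2-\|v^{(k+1)}-\hat x\|^2+\frac{\|g\|^2}{\theta^2\lambda_k^2}.$$
Completing the square, we obtain
$$E_{k+1}-E_k\le\theta^{-2}\big(\|g/\lambda_k+x^{(k+1)}-y^{(k)}\|^2-\|x^{(k+1)}-y^{(k)}\|^2\big).$$
The first norm on the right is at most $1$ by Step 2. $\square$

**Lemma 3.2.** *Let $\Lambda=\theta N\ge1$. Algorithm 1 uses $O(N(\Lambda+\ln N))$ solves, and*
$$\|\nabla F(x^{(N)})\|_{D^{-1}}\le(3+\Lambda)L\varrho\,e^{-\Lambda/2},\qquad\|x^{(N)}-\hat x\|\le(3+\Lambda)\varrho .$$

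*Proof.* We have $E_0\le2\varrho^2$ and $N\theta^{-2}=\Lambda\varrho^2$. Summing Lemma 3.1 gives, for $k\le N$,
$$E_k\le(2+\Lambda)\varrho^2,\qquad\sum_{j<N}\|x^{(j+1)}-y^{(j)}\|^2\le\frac{2+\Lambda}\theta\le3N.\tag{4}$$
The gradient bound follows from
$$\|\nabla F(x^{(N)})\|_{D^{-1}}^2\le2L\,(F(x^{(N)})-F(\hat x))\le L^2(1-\theta)^NE_N .$$

By Steps 1–3, the point $x^{(k+1)}$ is within distance $1$ of $(1-\theta)x^{(k)}+\theta v^{(k+1)}$. Induction and (4) give $\|x^{(k)}-\hat x\|\le\varrho\sqrt{2+\Lambda}+1/\theta\le(3+\Lambda)\varrho$.

By (4) and the Cauchy–Schwarz inequality, the lengths $\Delta$ in the $N$ calls to Lemma 2.3 sum to $O(N)$. Since $\theta\le1/2$, we also have $L/\lambda_k\le e^{2\Lambda}$. This gives the number of solves. $\square$

### 3.2 Weighted centers

The next lemma shows that a nearly stationary point of (2) reduces the gap and is central in the whole set $S(\Gamma)$.

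**Lemma 3.3.** *Assume (A1) and (3), let $F$ be given by (2), and let $y$ satisfy*
$$\nabla F(y)^T(y-y')\le1\qquad\text{for all }y'\in S(\Gamma).\tag{5}$$
*Put $u_i=z_i(y)/z_i(x)$ and $s_i=-\psi_i'(u_i)>0$. Then:*

*(i) $u_i\ge1/4$ for all $i$, and $\sum_is_iu_i\le29$;*

*(ii) $y\in S(5\Gamma/8)$;*

*(iii) $\sum_iw_i\,z_i(y')/z_i(y)\le54\|w\|_1$ for all $y'\in S(\Gamma)$.*

*Proof.* With $u_i'=z_i(y')/z_i(x)$, inequality (5) reads
$$\frac{24}\Gamma\,c^T(y'-y)+\sum_is_i(u_i'-u_i)\le1.\tag{6}$$
For $u_i\ge1/4$ we have $s_iu_i=w_i/\|w\|_1+(2u_i)^{-p}/n$. Together with the convexity of $\psi_i$, this yields
$$\sum_{u_i\ge1/2}s_iu_i\le2,\qquad s_i\ge\frac{4\cdot2^p}n\ge\frac{96}\varepsilon\quad\text{if }u_i\le\tfrac14.\tag{7}$$

(i) Let $t=\max\{0,-\min_iu_i\}$. Since $z_i(x)\le2$, we have $a_i^Ty\le1+2t$ for all $i$. Thus $c^Ty\le(1+2t)\gamma^*$. Take $y'=x$ in (6). By (A1), (3) and (7),
$$\sum_{u_i<1/2}s_i(1-u_i)\le3+\frac{24}\Gamma(\Gamma+2t\gamma^*)\le27+\frac{96t}\varepsilon .$$
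All terms on the left are positive. If $\min_iu_i<1/4$, the corresponding term alone is at least $(96/\varepsilon)(3/4+t)$, which is a contradiction. So all $u_i\ge1/4$, and hence $t=0$ and $y\in K$. Since $u_i\le1-u_i$ when $u_i<1/2$, we get $\sum_is_iu_i\le27+2$.

(ii) Let $y'$ be the midpoint of $x$ and a maximizer in (1). Then $c^Ty'\ge\gamma^*-\Gamma/2$, and $u_i'\ge1/2$ for all $i$. By (7) the sum in (6) is at least $-2$. Therefore $c^Ty\ge c^Ty'-\Gamma/8$.

(iii) For $y'\in S(\Gamma)$ we have $c^T(y-y')\le\Gamma$. So (6) gives $\sum_is_iu_i'\le1+29+24=54$. Now use $s_i\ge w_i/(\|w\|_1u_i)$. $\square$

The metric of the previous stage allows us to compute such a point quickly, whatever the weights are.

**Lemma 3.4.** *Assume (A1)–(A3) and (3). For any $w>0$, Step 1 of Algorithm 2 uses $O((d/\varepsilon)^{1/3}\ell^3)$ solves. Its output $y$ satisfies (5) and $\|\nabla F(y)\|_{D^{-1}}\le R^{-2}$.*

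*Proof.* For $u\ge1/4$,
$$\psi_i''(u)=\frac{w_i}{\|w\|_1u^2}+\frac{(p+1)(2u)^{-p}}{nu^2},$$
and $\psi_i''$ is constant for $u\le1/4$. Hence $\ln\psi_i''$ is $\kappa$-Lipschitz, and
$$\sum_i\sup\psi_i''\le16(1+(p+1)2^p)\le\kappa^22^p .$$
By (A2), a step $h$ changes the argument of each $\psi_i$ by at most $\|h\|_D$. So $F$ is $(\kappa^2D,2^p)$-stable.

A minimizer $\hat y$ of $F$ satisfies (5), so it lies in $S(\Gamma)$ by Lemma 3.3. By (A3), $\|\hat y-x\|_D\le R$. Lemma 3.2 therefore applies with $\varrho=\kappa R$ and $C_0\ell\le\Lambda\le C_0\ell+1$. Using (A3) once more, we get
$$\|\nabla F(y)\|_{D^{-1}}\le(3+\Lambda)2^p\kappa^2R\,e^{-\Lambda/2},\qquad\|y-y'\|_D\le(4+\Lambda)R\quad(y'\in S(\Gamma)).$$
The numbers $2^p$, $\kappa$ and $R$ are $e^{O(\ell)}$, so both assertions about $y$ hold when $C_0$ is large. The cost is $O(\ell^2(\kappa R)^{2/3})$, and $\kappa=O(\ell)$. $\square$

### 3.3 The new metric and the total number of solves

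The weights of a single round need not fit the center computed from them. The next lemma shows that their mismatch telescopes over the $J$ rounds of a stage.

**Lemma 3.5.** *Consider a stage in which all calls to Lemma 2.1 succeed, and let $S\subseteq K$. Suppose that for every $j$ we have $z(y_j)\ge\mu/4$ and*
$$\sum_iw_i^{(j)}\frac{z_i(y')}{z_i(y_j)}\le54\|w^{(j)}\|_1\qquad\text{for all }y'\in S.$$
*Then the new pair $(x^+,D^+)$ satisfies $z(x^+)\ge\mu$ and (A2). Moreover, $S$ has diameter at most $R$ in the norm of $D^+$.*

*Proof.* By the Cauchy–Schwarz inequality and Step 3,
$$(a_i^Th)^2\le(a_i^TD_j^{-1}a_i)\,\|h\|_{D_j}^2\le\frac{w_i^{(j+1)}}{w_i^{(j)}}\,z_i(y_j)\,\|h\|_{D_j}^2 .$$
Take the geometric mean over $j$. The product of the weight ratios is at most $3n\le2^J$. The other two geometric means are at most the corresponding arithmetic means. With $\bar z_i=J^{-1}\sum_jz_i(y_j)$, this gives
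$$(a_i^Th)^2\le2\mu\,\bar z_i\,\|h\|_{D^+}^2.\tag{8}$$
Now $z_i(x^+)=(1-\mu)\bar z_i+\mu\ge\mu$, and $z_i(x^+)^2\ge4\mu(1-\mu)\bar z_i\ge2\mu\bar z_i$. This proves the first part of (A2). The second part follows from $\|w^{(j)}\|_1\le3d$ and $z(y_j)\ge\mu/4$.

Let $y',y''\in S$. Their slacks lie in $[0,2]$, so
$$(a_i^T(y'-y''))^2=(z_i(y')-z_i(y''))^2\le2\,(z_i(y')+z_i(y'')).$$
Hence $\|y'-y''\|_{D_j}^2\le4\cdot54\cdot3d=648d$ for each $j$. It follows that $\|y'-y''\|_{D^+}^2\le648d/\mu=R^2$. $\square$

The main result now follows by induction over the stages.

**Theorem 3.1.** *With probability at least $1-1/(10m)$, Algorithm 2 stops after*
$$O\big((d/\varepsilon)^{1/3}\ln^5(4m/\varepsilon)\big)$$
*solves and yields $x$ and $\xi$ such that*
$$\|Ax\|_\infty\le1,\qquad c^Tx\ge\frac{\gamma^*}{1+\varepsilon},\qquad A^T\xi=c,\qquad\|\xi\|_1\le(1+2\varepsilon)\gamma^* .$$

*Proof.* Suppose first that all calls to Lemma 2.1 succeed.

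In the initial stage $z(y_j)=1$, so Lemma 3.5 applies with $S=K$. Thus $K$ contains the unit ball of $D$ and lies in the ball of radius $R$, both centered at $0$. Hence the first value of $\Gamma$ satisfies $\gamma^*\le\Gamma\le R\gamma^*$, and (A1)–(A3) hold with $x=0$.

In a later stage, Lemmas 3.4 and 3.3 give the hypotheses of Lemma 3.5 with $S=S(\Gamma)\supseteq S(3\Gamma/4)$. By Lemma 3.3(ii) and (3),
$$c^Tx^+\ge\gamma^*-\tfrac58\Gamma-\mu\gamma^*\ge\gamma^*-\tfrac34\Gamma .$$
So (A1)–(A3) are preserved.

By (3) there are $O(\ln(R/\varepsilon))=O(\ell)$ stages, each with $J=O(\ell)$ rounds. Lemma 3.4 then gives the number of solves. For large $C_0$, a union bound over these $O(\ell^2)$ rounds gives the probability. At termination, $\gamma^*\le c^Tx+\Gamma\le(1+\varepsilon)c^Tx$.

It remains to construct $\xi$. Let $x$, $\Gamma$ and $D=\sum_i\omega_ia_ia_i^T$ be the data at the start of the last stage, which is not the initial one. Let $y$ be one of the centers of that stage, with $F$, $u_i$ and $s_i$ as in Lemma 3.3. Put $e_i=\omega_ia_i^TD^{-1}\nabla F(y)$. Then $\sum_ie_ia_i=\nabla F(y)$, and by (A2) and Lemma 3.4,
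$$\sum_i|e_i|\le\Big(\sum_i\omega_i\Big)^{1/2}\|\nabla F(y)\|_{D^{-1}}\le1 .$$
The numbers $\zeta_i=\frac\Gamma{24}\,(s_i/z_i(x)-e_i)$ satisfy $\sum_i\zeta_ia_i=c$. Since $1=z_i(y)+a_i^Ty$,
$$\sum_i\frac{s_i}{z_i(x)}=\sum_is_iu_i+\frac{24}\Gamma c^Ty+\sum_ie_i\,a_i^Ty\le30+\frac{24\gamma^*}\Gamma .$$
Set $\xi_i=\zeta_i-\zeta_{m+i}$ for $i\le m$. Then $A^T\xi=c$ and $\|\xi\|_1\le\gamma^*+31\Gamma/24$. The stopping test gives $3\Gamma/4\le\varepsilon\gamma^*$, which completes the proof. $\square$

**Remark 3.1.** There is a deterministic variant. Take $J=1$ and $w^{(1)}=(1,\dots,1)$, omit Step 3, and replace $d$ by $m$ in $R$ and in (A2). Inequality (8) is then immediate, and $\|w^{(1)}\|_1\le3m$. The rest of the proof is unchanged and gives $\widetilde O((m/\varepsilon)^{1/3})$ solves. Zero rows are allowed in this variant.

**Remark 3.2.** The order of $R$ cannot be improved. Let $A=I$, $c=(1,\dots,1)^T$ and $\Gamma=\varepsilon d\ge2$, and suppose that (A1) and (A2) hold. At least half of the coordinates have $1-x_i\le2\varepsilon$, and for these $D_{ii}\ge1/(4\varepsilon^2)$. Choose $k=\lfloor\varepsilon d/2\rfloor$ of them. Every vector with entries $\pm2$ on these coordinates and $0$ elsewhere is a difference of two points of $S(\Gamma)$. Averaging over the signs shows that the squared diameter is at least $k/\varepsilon^2\ge d/(4\varepsilon)$.

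## 4 Applications to regression

In this section $A$ has full column rank and may have zero rows. We assume that $b$ is not in the range of $A$, since otherwise one solve suffices.

### 4.1 Chebyshev regression

**Corollary 4.1.** *With high probability, $\widetilde O((d/\varepsilon)^{1/3})$ solves yield $x$ with $\|Ax-b\|_\infty\le(1+\varepsilon)\min_{x'}\|Ax'-b\|_\infty$.*

*Proof.* Apply Theorem 3.1 to the nonzero rows of $[A,-b]$, with $c$ the last coordinate vector. Then $\gamma^*$ is the reciprocal of the optimal residual norm. If $(x,t)$ is the output, then $\|A(x/t)-b\|_\infty\le1/t\le(1+\varepsilon)/\gamma^*$. By block elimination, a solve for $[A,-b]$ costs two solves for $A$. $\square$

### 4.2 Least absolute deviations

**Corollary 4.2.** *A deterministic algorithm with $\widetilde O((m/\varepsilon)^{1/3})$ solves yields $x$ with $\|Ax-b\|_1\le(1+\varepsilon)\min_{x'}\|Ax'-b\|_1$.*

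*Proof.* Let the columns of $M$ be a basis of $\ker A^T$. The residuals $b-Ax$ are exactly the solutions of $M^T\xi=M^Tb$. Apply Remark 3.1 to $M$ and $c=M^Tb$ with accuracy $\varepsilon/2$, and recover $x$ from $\xi$ by one more solve.

The matrix $M$ is never formed. Each point $y$ is stored as $My$, and each gradient $M^Tv$ is stored as $v$. The identity
$$M(M^T\Omega M)^{-1}M^T=\Omega^{-1}-\Omega^{-1}A(A^T\Omega^{-1}A)^{-1}A^T\Omega^{-1}$$
then turns a solve for $M$ into a solve for $A$. $\square$

### 4.3 Least absolute deviations with bounded residuals

Let $r(x)=Ax-b$ and $f(x)=\|r(x)\|_1$, with minimum $f^*$. Sums now run over $i\le m$. Suppose we know numbers $\rho_i>0$ such that the residual $r^*$ of some minimizer $x^*$ satisfies $|r_i^*|\le\rho_i$, and put $B=\sum_i\rho_i$.

Nesterov's smoothing [20] in the fixed metric $\sum_ia_ia_i^T/\rho_i$ reaches error $\varepsilon B$ with $O(1/\varepsilon)$ solves. For the related packing and covering programs, the order $1/\varepsilon$ is optimal for deterministic methods that use only matrix–vector products [8]. For unit capacity flows, a square root dependence on the accuracy underlies [11], but each iteration there solves a mixed $\ell_2$–$\ell_p$ problem. We obtain the square root for every $A$ with linear systems only.

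A stage starts from a point $\bar x$ with residual $\bar r$ and a number $\eta\le1/10$. With $t_i=|\bar r_i|+\eta\rho_i$, we require
$$f(\bar x)\le f^*+10\eta B,\qquad\sum_i\frac{\rho_i|r_i^*|}{t_i}\le20B.\tag{9}$$
Define $D=\sum_ia_ia_i^T/t_i$ and
$$F(x)=\sum_i\phi_i(r_i(x))+\frac\eta8\|x-\bar x\|_D^2,\qquad\phi_i'(r)=\frac r{\max\{t_i/2,\ |r|+\eta\rho_i\}}.$$
Each $\phi_i'$ is increasing, bounded by $1$ in absolute value, and $(2/t_i)$-Lipschitz. So in the metric $D$ the function $F$ is $(\eta/4)$-strongly convex and has a $3$-Lipschitz gradient.

**Lemma 4.1.** *If (9) holds and $\|\nabla F(x)\|_{D^{-1}}\le\eta\sqrt B/8$, then (9) also holds with $x$ and $3\eta/4$ in place of $\bar x$ and $\eta$.*

*Proof.* Since $f(\bar x)\le2B$, we have
$$\|x^*-\bar x\|_D^2\le2\sum_i\frac{(r_i^*)^2+\bar r_i^2}{t_i}\le44B .$$
Thus the midpoint $x'=(\bar x+x^*)/2$ satisfies $\|x'-\bar x\|_D\le\sqrt{11B}$. Write $r=r(x)$, $r'=r(x')$, $g_i=\phi_i'(r_i)$ and $\delta=\|x-x'\|_D$. Pairing $\nabla F(x)$ with $x-x'$ gives
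$$\sum_ig_i(r_i-r_i')\le\frac\eta4\Big(\big(\tfrac12+\sqrt{11}\big)\sqrt B\,\delta-\delta^2\Big)\le\eta B.\tag{10}$$

Put $q_i=(t_i+|r_i^*|)/2$ and $\pi_i=\eta\rho_i/(|r_i|+\eta\rho_i)$. Then $q_i\ge\max\{|r_i'|,t_i/2\}$. Also $|g_i|\le1-\pi_i$, with equality whenever $|r_i|\ge q_i$. Therefore
$$g_i(r_i-r_i')\ge|g_i|(|r_i|-q_i)\ge(1-\pi_i)(|r_i|-q_i)\ge|r_i|-q_i-\eta\rho_i+\tfrac12\pi_i|r_i^*| .$$
By (9), $\sum_iq_i\le f^*+\frac{11}2\eta B$. Summing over $i$ and using (10), we obtain
$$f(x)+\frac\eta2\sum_i\frac{\rho_i|r_i^*|}{|r_i|+\eta\rho_i}\le f^*+\frac{15}2\,\eta B .$$
This contains the first inequality required. Since $f(x)\ge f^*$, it also bounds the sum by $15B$. Replacing $\eta$ by $3\eta/4$ in the denominators raises that bound to at most $20B$. $\square$

**Theorem 4.1.** *A point with $f(x)\le f^*+\varepsilon B$ can be computed deterministically with $O(\varepsilon^{-1/2}\ln(2/\varepsilon))$ solves, which involve only $O(\ln(2/\varepsilon))$ distinct matrices.*

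*Proof.* Start with $\eta=1/10$ and the minimizer $\bar x$ of $\sum_ir_i(x)^2/\rho_i$. This minimum is at most $B$, so $f(\bar x)\le B$ by the Cauchy–Schwarz inequality. Since $t_i\ge\rho_i/10$, condition (9) holds.

In each stage put $q=\eta/12$ and $x^{(-1)}=x^{(0)}=\bar x$, and run
$$y^{(k)}=x^{(k)}+\frac{1-\sqrt q}{1+\sqrt q}\,(x^{(k)}-x^{(k-1)}),\qquad x^{(k+1)}=y^{(k)}-\tfrac13D^{-1}\nabla F(y^{(k)}).$$
This is the scaled iteration of [2] with Nesterov's constant parameter for condition number $1/q$. By [19, Section 2.2.1],
$$F(x^{(k)})-\min F\le2(1-\sqrt q)^k\,(F(\bar x)-\min F).$$
Moreover $\|\nabla F(\bar x)\|_{D^{-1}}^2\le\sum_it_i\le3B$. Smoothness and strong convexity then give $\|\nabla F(x^{(k)})\|_{D^{-1}}^2\le6B(1-\sqrt q)^k/q$.

So Lemma 4.1 applies after $O(\eta^{-1/2}\ln(1/\eta))$ solves. We stop when $10\eta\le\varepsilon$. The values of $\eta$ decrease geometrically, and summing the costs proves the claim. $\square$

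For example, the minimum $s$–$t$ cut problem in a connected undirected graph has this form, with $\rho_i$ the capacity of edge $i$. Some level set of the computed potential $x$ is a cut of capacity at most $f(x)$. With unit capacities, a $(1+\varepsilon)$-approximate cut thus takes $\widetilde O(\sqrt{m/(\varepsilon f^*)})$ Laplacian solves, whereas the electrical flow method of [15] uses $\widetilde O(\varepsilon^{-1}\sqrt{m/f^*})$. This comparison concerns the number of solves, since other techniques give almost linear sequential time on graphs [4].

## 5 Conclusions

Extrapolation in a metric inversely proportional to the slacks solves $\ell_\infty$ regression and basis pursuit with $\widetilde O((d/\varepsilon)^{1/3})$ weighted least squares problems. For $\ell_1$ regression with bounded residuals it gives the dimension-free count $O(\varepsilon^{-1/2}\ln(2/\varepsilon))$. In both cases, changing the metric replaces $\varepsilon$ by $\sqrt\varepsilon$ in the bound known for a fixed metric.

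Remark 3.2 and the lower bound of [3] show that neither the radius $\sqrt{d/\varepsilon}$ nor the power $2/3$ can be improved separately. They do not give a lower bound for regression itself, and the optimality of $(d/\varepsilon)^{1/3}$ remains open. The analysis assumes exact solves, and the constants and logarithmic factors have not been optimized.
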